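# A contact interaction between two independent Brownian motions in the critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two independent Brownian paths in $\mathbb R^4$ do not meet and have no intersection local time. We show that they nevertheless carry a nontrivial contact interaction. Freeze one path, and weight the other by $e^{\beta F_n}$, where $F_n$ is the intersection functional mollified at distance $e^{-n/2}$. If $2\pi^2/\beta=n+\log n+\text{const}$, the associated Schrödinger operators converge in the norm resolvent sense, and the weighted path measures converge weakly. In the limit the paths meet with positive probability, and $F_n/n^2$ becomes a random variable that is positive exactly when they do. The family of limits does not depend on the mollifier. On one side of this window the limit is free, and on the other side the ground state energy diverges. The proof is a renormalization argument whose stability comes from the sharp Sobolev inequality.

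*Keywords:* Limit theorem, intersection local time, critical dimension, contact interaction, renormalization.

*Subject Classification:* Primary 60F17; Secondary 60J65, 60K37, 81Q10.

## 1. Introduction

Let $X$ and $W$ be independent standard Brownian motions in $\mathbb R^4$, with $W_0=0$. Let $f$ be a bounded probability density on $\mathbb R^4$ with compact support. For $n\ge2$ put $\varepsilon=e^{-n/2}$ and
$$\mu_n(x)=\int_0^1\varepsilon^{-4}f\Big(\frac{x-W_v}{\varepsilon}\Big)dv,\qquad F_n=\int_0^1\mu_n(X_u)\,du .$$
The Hurst index $H=1/2$ and the dimension $d=4$ satisfy the critical relation $Hd=2$. When $X_0=0$, scaling shows that $F_n$ has the law of $\int_0^{e^n}\!\int_0^{e^n}f(X_u-W_v)\,du\,dv$. The following limit law goes back to Le Gall [15].

**Theorem 1.1.** *If $X_0=0$, then $F_n/n$ converges in law to $\eta^2/(4\pi^2)$, where $\eta$ is a standard normal variable.*

Below the critical dimension, the analogue of $F_n$ converges to the intersection local time, which serves as the interaction energy of two polymers. We ask whether any interaction survives at the critical dimension. That is, can constants $\beta_n$ be chosen so that the weight $e^{\beta_nF_n}$ has a nontrivial effect in the limit?

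If the paths start apart, then $F_n=0$ for all large $n$, so repulsion has no effect. For attraction, Theorem 1.1 points to $\beta_n\sim2\pi^2/n$, where the exponential moments of the limit law become infinite. A limit in law cannot tell what happens there.

We freeze $W$ and take deterministic constants $\beta_n>0$. By the Feynman–Kac formula, the weight corresponds to the operator
$$\mathbf H_n=-\tfrac12\Delta-\beta_n\mu_n\quad\text{on }L^2(\mathbb R^4).$$
With $\gamma$ denoting Euler's constant, define $\vartheta_n$ by
$$\frac{2\pi^2}{\beta_n}=n+\log n+c_f+\vartheta_n,\qquad c_f=\log2-\gamma-2\iint f(y)f(y')\log|y-y'|\,dy\,dy'. \tag{1.1}$$
Our two main theorems describe the limits of the operators and of the paths.

**Theorem 1.2.** *There are self-adjoint operators $\mathbf H^\vartheta$, $\vartheta\in\mathbb R$, on $L^2(\mathbb R^4)$ which are determined by $W$ and do not depend on $f$. Almost surely they are bounded below, pairwise distinct and different from $-\frac12\Delta$, and they agree with $-\frac12\Delta$ on $C_c^\infty(\mathbb R^4\setminus W[0,1])$. The following limits hold in probability.*

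*(i) If $\vartheta_n\to\vartheta\in\mathbb R$, then $\|(\mathbf H_n-\iota)^{-1}-(\mathbf H^\vartheta-\iota)^{-1}\|\to0$ and $\inf\operatorname{spec}\mathbf H_n\to\inf\operatorname{spec}\mathbf H^\vartheta$. Here $\iota=\sqrt{-1}$.*

*(ii) If $\vartheta_n\to+\infty$, the same holds with $-\frac12\Delta$ in place of $\mathbf H^\vartheta$.*

*(iii) If $\vartheta_n\to-\infty$, then $\inf\operatorname{spec}\mathbf H_n\to-\infty$.*

Let $X_0$ have a bounded density $\psi$ with compact support. Write $\mathbf P$ and $\mathbf E$ for the law of $X$ on $C([0,1];\mathbb R^4)$ and the corresponding expectation. Set $L_n=2\pi^2F_n/n^2$. Given $W$, define a finite measure on pairs (path, $l$), with $l\ge0$, by
$$\mathbf Q_n(\,\cdot\,)=\mathbf E\big[e^{\beta_nF_n};\ (X,L_n)\in\cdot\,\big].$$

**Theorem 1.3.** *If $\vartheta_n\to\vartheta\in\mathbb R$, then $\mathbf Q_n$ converges weakly, in probability, to a finite measure $\mathbf Q^\vartheta$ which does not depend on $f$. Almost surely,*
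$$\mathbf Q^\vartheta=\mathbf P\otimes\delta_0+\mathbf Q_*^\vartheta ,$$
*where $\mathbf Q_*^\vartheta$ is a nonzero measure carried by $\{X[0,1]\cap W[0,1]\neq\emptyset,\ l>0\}$. Moreover, $d\mathbf Q^{\vartheta+s}=e^{-sl}\,d\mathbf Q^\vartheta$ for all $s\in\mathbb R$.*

The proof also locates the coupling at which a bound state appears.

**Theorem 1.4.** *Let $\beta_n^*=\sup\{\beta:-\frac12\Delta-\beta\mu_n\ge0\}$. Then $2\pi^2/\beta^*_n-n-\log n-c_f$ converges in probability to a finite random variable which does not depend on $f$.*

**Remark 1.5.** Theorem 1.3 contains a precise large deviation statement for $F_n$ at the scale $n^2$. Take $\vartheta_n=-c_f$, so that $\beta_nF_n=(n-\log n+o(1))L_n$. For continuous $\chi$ with compact support we obtain, in probability,
$$\mathbf E\big[\chi(L_n)\,e^{nL_n}\,n^{-L_n}\big]\longrightarrow\int\chi(l)\,d\mathbf Q^{-c_f}.$$

**Remark 1.6.** Our results concern the Brownian case of $Hd=2$, with one path frozen. The proofs use the Markov property, and we make no claim for other Hurst indices.

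Limit laws for critical functionals of several Brownian motions are due to Le Gall [15] and Biane [6]. Bi and Xu [5] treated fractional Brownian motions, and Song, Xu and Yu [17] studied first and second order laws for a class of Gaussian processes. These works describe typical values of the functional.

The model for Theorem 1.2 is the point interaction in the plane [3]. It governs the moments of the critical two-dimensional stochastic heat flow [7, 13]. There is a similar theory for smooth curves in $\mathbb R^3$ [12]. Interactions carried by a Brownian path were introduced by Albeverio, Fenstad, Høegh-Krohn, Karwowski and Lindstrøm [2], with polymers and quantum fields in view. In dimensions four and five they used nonstandard analysis and an infinitesimal coupling that may depend on the point and on the path. Operator-theoretic constructions of singular perturbations appear in [9, 16]. To our knowledge, it was not known whether a constant, nonrandom coupling can give a nontrivial limit. The term $\log n$ in (1.1), which is absent for a point in the plane, also appears to be new.

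The proof studies the random kernel $|W_s-W_t|^{-2}$ as an operator in the time variable. The concentration of its row sums is central to Lawler's work [14], and its renormalized double integral occurs in Asselah, Schapira and Sousi [4]. We need to control the whole operator, and three ideas make this possible.

The first concerns stability. Relative to constants, a function varying on the time scale $e^{-k}$ loses $k$ in the mean quadratic form. Exceptional clumps of the path at that scale also produce a gain of order $k$, so scaling cannot decide which effect wins. Two applications of the sharp Sobolev inequality bound the gain by about $\frac34k$. (The Sobolev constant also governs large deviations of self-intersections in the critical dimension; see Castell [8].)

The second concerns the term $\log n$. The row sums fluctuate with variance one per unit of $k$. Their second order effect is therefore $\int^n dk/k$.

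The third concerns convergence. We use a Schur complement, as in Feshbach's method, to compare the regularizations $n$ and $2n$ with one finite matrix. Averaging over the position of the cut creates a gap between the scales at negligible cost.

Section 2 sets up the scale decomposition. Theorems 1.2 and 1.4 are proved in Section 3, and Theorem 1.3 in Section 4. The Appendix contains the estimates on occupation measures, including the one based on the Sobolev inequality.

We write $\mathbb P$ and $\mathbb E$ for probability and expectation over $W$. The positive constants $c$ and $C$ may depend on $f$ and vary between occurrences. For $\lambda\ge0$, $G_\lambda$ is the kernel of $(\lambda-\frac12\Delta)^{-1}$, so that $G_0(x)=(2\pi^2|x|^2)^{-1}$. Hilbert spaces are real, and are complexified when resolvents are taken.

## 2. Preliminaries

Until the end of part (II) of Section 3, we fix a large $n$ and use a regularization index $m\in[n,2n]$. Thus $\varepsilon=e^{-m/2}$. Put
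$$N=\lfloor m/\log2\rfloor,\qquad B=\lceil\log^2n\rceil,\qquad M=B^{22}.$$
Note that $\varepsilon^2\le2^{-N}\le2\varepsilon^2$. A quantity is *negligible* if it is $O(n^{-q})$ for every $q$, uniformly in $m$ and in all indices. An example is $n^C2^{-cB}$. An event is *very likely* if its complement has negligible probability. For operators, $S\approx S'$ means that $\|S-S'\|$ is negligible.

Let $\mathcal H=L^2([0,1]\times\mathbb R^4,\,dt\,f(y)dy)$, and let $\mathcal H_0=L^2[0,1]$ be the subspace of functions of $t$. For $z=(t,y)$ put $Z(z)=W_t+\varepsilon y$. Let $K$ be the operator on $\mathcal H$ with kernel $|Z(z)-Z(z')|^{-2}$. For a random operator $S$ and a random function $u$, write
$$\tau(S)=\mathbb E\langle1,S1\rangle,\qquad \|u\|_{(q)}=\big(\mathbb E\langle1,|u|^q\rangle\big)^{1/q}.$$
The main object of the proof is
$$A_m=\tau(K)+\log m-K .$$

Fix a smooth radial function $\rho\ge0$, supported in the unit ball, with $\widehat\rho\ge0$. Normalize it so that $\int_0^\infty\rho(\sqrt v\,x)\,dv=|x|^{-2}$. Define
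$$g_0(x)=\int_0^2\rho(\sqrt v\,x)\,dv,\qquad g_k(x)=\int_{2^k}^{2^{k+1}}\rho(\sqrt v\,x)\,dv\quad(k\ge1).$$
These functions are nonnegative and positive definite, and their sum is $|x|^{-2}$. They satisfy $g_k\le C2^k$, $|\nabla g_k|\le C2^{3k/2}$ and $|\Delta g_k|\le C4^k$. For $k\ge1$, $g_k$ vanishes on $\{|x|\ge2^{-k/2}\}$.

For $k<N$, let $K_k$ have kernel $g_k(Z(z)-Z(z'))$. Define $K_N$ in the same way from $\sum_{k\ge N}g_k$. Then $K=\sum_{k=0}^NK_k$, and each $K_k$ is a nonnegative operator.

For $0\le k\le N$, let $P_k$ be the conditional expectation on $\mathcal H$ given the dyadic interval of length $2^{-k}$ containing $t$. Set $P_k=0$ for $k<0$ and $P_k=I$ for $k>N$. Put
$$D_k=P_k-P_{k-1},\qquad\tau_k=\tau(K_k),\qquad\Phi_k=K_k-\tau_kP_k,\qquad\nu_a=\sum_{0\le k<a}\tau_k .$$
With this notation,
$$A_m=\mathcal L-\Phi+\log m,\qquad\text{where}\quad\mathcal L=\sum_{a=0}^{N+1}\nu_aD_a,\quad\Phi=\sum_{k=0}^N\Phi_k. \tag{2.1}$$

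Let $\ell(x,r)$ be the time that $W$ spends within distance $r$ of $x$ during $[0,1]$, and put
$$Y=1+\max_{0\le k\le N}\sup_x2^k\ell(x,2^{-k/2}).$$
Cutting time into intervals of length $2^{-k}$ shows that $W[0,1]$ meets, on average, at most $C2^k$ cubes of a grid of mesh at least $2^{-k/2}$. The strong Markov property and Lemma 5.1 then give $\mathbb P(Y>x)\le C2^Ne^{-cx}$. Hence $\mathbb EY^q\le C_qn^q$. Together with Gaussian tail bounds, this shows that the following event is very likely:
$$Y\le n^2,\qquad |W_s-W_t|\le n2^{-k/2}\quad\text{whenever }|s-t|\le2^{-k},\ 0\le k\le N. \tag{2.2}$$

The kernel of $K_0$ is bounded, and
$$K_k1(t,y)\le C2^k\ell(W_t,C2^{-k/2})\le CY,\qquad1\le k\le N. \tag{2.3}$$
For $k=N$, this follows by integrating first in $y'$ and using $\int g_k\le C2^{-k}$. The same calculation shows that the part of $K_N$ coming from $\sum_{k>N+B}g_k$ has norm at most $CY2^{-B}$. By Schur's test, $\|K_k\|\le CY$. Consequently, events of negligible probability contribute negligibly to the moments considered below.

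**Lemma 2.1.** *(i) For $q<\infty$, $\|K_k1\|_{(q)}\le C_q$. For every random function $u$, $\|\Phi_ku\|_{(2)}\le C\|u\|_{(4)}$.*

*(ii) For $0\le a\le N$,*
$$\nu_{a+1}=a\log2+O(1),\qquad\Big\|\sum_{k\le a}\Phi_k1\Big\|_{(2)}=\sqrt{a\log2}+O(1).$$

*Proof.* (i) The case $k=0$ is clear. For $k\ge1$, apply Lemma 5.1 on both sides of $t$. It shows that $2^k\ell(W_t,C2^{-k/2})$ has bounded moments of all orders. After enlarging $C$, this variable bounds a constant multiple of $K_k1$, and its square bounds a constant multiple of $K_k^21$. Since $(K_ku)^2\le K_k1\cdot K_k(u^2)$,
$$\|K_ku\|_{(2)}^2\le\mathbb E\langle K_k^21,u^2\rangle\le C\|u\|_{(4)}^2 .$$
Also $0\le\tau_k\le C$, which proves (i).

(ii) Put $\delta=2^{-a}$ and $u(x)=\frac12\log(|x|^2+\delta)$. Then
$$\tfrac12\Delta u=\frac{|x|^2+2\delta}{(|x|^2+\delta)^2},\qquad|\nabla u|^2=\frac{|x|^2}{(|x|^2+\delta)^2}.$$
For fixed $(t,y)$, write $\sum_{k\le a}K_k1(t,y)=\int_0^1\Gamma(W_s-W_t)\,ds$. The deterministic function $\Gamma$ is bounded by $C/\delta$. For $|x|\ge C\sqrt\delta$ it is an average of $|x+x'|^{-2}$ over $|x'|\le C\varepsilon$. Hence
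$$\big|\Gamma-\tfrac12\Delta u\big|+\big||\nabla u|^2-\tfrac12\Delta u\big|\le C\sqrt\delta\,(|x|^2+\delta)^{-3/2}.$$
The right side has a Green potential bounded uniformly in $\delta$. By Lemma 5.1, its integral along a Brownian path has bounded second moment.

For a Brownian motion $W'$ from the origin and $T\le1$, Itô's formula now gives
$$\int_0^T\Gamma(W'_s)\,ds=\tfrac12\log\tfrac1\delta-\int_0^T\nabla u(W'_s)\cdot dW'_s+O_{L^2}(1+|\log T|).$$
The same formula shows that the stochastic integral has variance $\frac12\log\frac1\delta+O(1+|\log T|)$. Apply this to the two independent motions issuing from time $t$, with $T=t$ and $T=1-t$. Integration over $(t,y)$ gives both assertions. ∎

**Lemma 2.2.** *It is very likely that all of the following hold.*

*(i) $(I-P_{k+B})K_k\approx0$ for $0\le k\le N$.*

*(ii) If $0\le i\le N-B$ and $S$ is a product of at most six operators from $\{K_k,P_k:\ i+B\le k\le N\}$, then $P_iSP_i\approx\tau(S)P_i$.*

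*Proof.* For (i) we may assume $k+B\le N$. On (2.2), the kernel of $(I-P_{k+B})K_k$ is bounded in absolute value by $Cn2^{k-B/2}$. For $k\ge1$ it vanishes unless $|W_t-W_{t'}|\le C2^{-k/2}$. Schur's test bounds the norm by $CnY2^{-B/2}$.

For (ii) there are polynomially many pairs $(i,S)$, so it suffices to treat one. Put $a=i+B$, $b=i+\lfloor B/2\rfloor$ and $r=6n2^{-a/2}$. Call the dyadic intervals of length $2^{-b}$ *blocks*. Call a time $t$ *exposed* if $|W_t-W_s|\le r$ for some $s\in[0,1]$ outside the block of $t$.

**Step 1.** We show that, very likely, the exposed times in each block have measure at most $n^C2^{-a}$.

Consider a block starting at $s_0>0$, and let $\Sigma$ be the closed $r$-neighborhood of $W[0,s_0]$. Suppose that the path up to time $s_0$ obeys the bounds in (2.2). Then
$$1_\Sigma(x)\le2^a\int_0^{s_0}1_{\{|x-W_s|\le2r\}}\,ds .$$
Summing over dyadic shells, we obtain
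$$G_0*1_\Sigma(x)\le C2^ar^4\int_0^{s_0}\frac{ds}{|x-W_s|^2+2^{-a}}\le Cn^72^{-a}.$$
Condition on the path up to $s_0$ and apply Lemma 5.1. The time later spent in $\Sigma$ exceeds $Cn^92^{-a}$ with probability at most $2e^{-n^2/2}$. Time reversal treats the part of the path after the block. A union bound over the $2^b\le e^{2n}$ blocks proves the claim.

**Step 2.** Form $S^\circ$ by restricting the kernel of each factor of $S$ to pairs of times in the same block. On (2.2), each factor connects only times whose positions differ by at most $n2^{-a/2}$. A chain of at most six such steps from an unexposed time therefore stays in its block.

It follows that the row and column integrals of the nonnegative kernel of $S-S^\circ$ vanish at unexposed times. They are at most $n^C$ elsewhere. By Step 1 and Schur's test,
$$\|P_i(S-S^\circ)P_i\|\le n^C2^{b-a}.$$

**Step 3.** For a block $E$ put $\zeta_E=2^b\langle1_E,S^\circ1_E\rangle$. These variables are independent and identically distributed, and they are at most $n^C$ on (2.2). The operator $P_iS^\circ P_i$ is diagonal in the basis of indicators of dyadic intervals of length $2^{-i}$. Each diagonal entry is an average of $2^{b-i}$ of the $\zeta_E$.

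Apply Hoeffding's inequality to $\zeta_E\wedge n^C$, with deviation $n^{C+1}2^{-(b-i)/2}$. The failure probability for each entry is at most $2e^{-2n^2}$. Thus, very likely, $P_iSP_i\approx sP_i$ for a deterministic number $s\in[0,n^C]$. Pairing with $1$ and taking expectations shows that $s-\tau(S)$ is negligible. ∎

Taking $S=K_k$ and $S=K_k^2$, we see that, very likely, for all $k$,
$$\Phi_k\approx P_{k+B}\Phi_kP_{k+B},\qquad P_{k-B}\Phi_kP_{k-B}\approx0,\qquad\|\Phi_kP_{k-B}\|\le C. \tag{2.4}$$

## 3. Proof of Theorem 1.2

The proof has four parts. We bound $A_m$ from below, eliminate its small scales, construct its limit, and then return to $\mathbf H_n$.

### (I) Stability

**Lemma 3.1.** *It is very likely that, for all $0\le a\le b\le N$ with $b-a\le B^2$,*
$$\|K_a+\dots+K_b\|\le0.8\,a\log2+B^{21}.$$

*Proof.* On (2.2) we may discard $g_0$ and $\sum_{k>N+B}g_k$ at a bounded cost. Let $\Gamma$ be the sum of the remaining $g_k$, and let $K'$ be the corresponding operator. The function $\Gamma$ has range at most $r=2^{-a/2}$, and
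$$0\le\widehat\Gamma(\xi)\le4\pi^2|\xi|^{-2},\qquad|\Delta\Gamma(0)|\le C4^{b+B}. \tag{3.1}$$

For a cube $Q$, let $K'_Q$ be the compression of $K'$ to $\{Z\in Q\}$. Take a uniformly shifted grid of mesh $Br$. Two points at distance at most $r$ lie in the same cell with probability at least $1-4/B$. Since the kernel is nonnegative,
$$\|K'\|\le(1-4/B)^{-1}\sup_Q\|K'_Q\|. \tag{3.2}$$
Here it suffices to let $Q$ range over the cubes of side $2Br$ with corners in $Br\mathbb Z^4$, because every cell lies in one of them.

Let $h$ be a unit vector supported in $\{Z\in Q\}$ with $\langle h,K'h\rangle>0$. Let $\sigma$ be the image of $h\,dt\,f(y)dy$ under $Z$, and put $\varphi=\Gamma*\sigma/\langle h,K'h\rangle^{1/2}$. By (3.1), Plancherel's theorem and the Cauchy–Schwarz inequality,
$$\|\nabla\varphi\|_2^2\le4\pi^2,\qquad\|\nabla\varphi\|_\infty\le C2^{b+B},\qquad\langle h,K'h\rangle=\Big(\int\varphi\,d\sigma\Big)^2\le\int_Q\varphi^2\mu_m\,dx .$$

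Translate and rescale $Q$ to the unit cube, replacing $\varphi$ by $2Br\,\varphi(2Br\,\cdot)$ and rescaling time diffusively. This preserves the Dirichlet integral and the last integral above. The gradient bound becomes $CB^22^{B^2+B}\le2^{J/2}$, where $J=3B^2$.

Apply Lemma 5.2 from the first time that $W$ comes within $C\varepsilon$ of $Q$. The expected number of cubes for which this happens before time $1$ is at most $C2^a$. For $x=0.79\,a\log2+J^{10}$, we get
$$\mathbb P\big(\sup_Q\|K'_Q\|>x\big)\le C2^ae^{-1.28x}\le Ce^{-J^{10}},$$
since $1.28\cdot0.79>1$. Now use (3.2) and sum over $a$ and $b$. ∎

**Proposition 3.2.** *It is very likely that $\ \frac1{10}\mathcal L+1\le A_m+M\le Cn$.*

*Proof.* The upper bound follows from $K\ge0$ and Lemma 2.1(ii). For the lower bound, partition $\{0,\dots,N\}$ into bands by cutting at one residue class modulo $B^2$.

For a band $[a,b]$ put $\Pi=P_{b+B}-P_{a-B}$ and $\Phi_{[a,b]}=\sum_{k=a}^b\Phi_k$. Let $\|h\|=1$. By (2.4), up to a negligible error,
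$$\langle h,\Phi_{[a,b]}h\rangle=\langle\Pi h,\Phi_{[a,b]}\Pi h\rangle+2\langle\Pi h,\Phi_{[a,b]}P_{a-B}h\rangle .$$
The last term is at most $CB^2\|\Pi h\|$, again by (2.4). Since $\Phi_k\le K_k$, Lemma 3.1 and Young's inequality give
$$\langle h,\Phi_{[a,b]}h\rangle\le\big(0.81(a+1)\log2+B^{21}\big)\|\Pi h\|^2+\frac{CB^4}{a+1}.$$

The projection $D_i$ occurs in $\Pi$ only if $a-B<i\le b+B$. The number of such bands, averaged over the residue class, is at most $1+2/B$. Summing over bands and averaging, we obtain
$$\langle h,\Phi h\rangle\le0.81\Big(1+\frac2B\Big)\sum_ii\log2\,\|D_ih\|^2+CB^{21}\le0.9\,\langle h,\mathcal Lh\rangle+CB^{21}.$$
The result follows from (2.1). ∎

### (II) Elimination of the small scales

For an integer $j\in[n/8,n/4]$, put
$$P=P_j,\qquad\overline P=I-P_{j+2B},\qquad\Psi=\sum_{k=j+B}^N\Phi_k,\qquad\mathcal G=\sum_{a=j+2B+1}^{N+1}\nu_a^{-1}D_a .$$
Then $\mathcal L\mathcal G=\overline P$ and $\|\mathcal G\|\le C/n$. On the event (2.4), $\overline P\Phi\approx\overline P\Psi$.

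**Lemma 3.3.** *We have*
$$\tau(\Psi\overline P\Psi)\le CB^2n,\qquad\tau(\Psi\mathcal G\Psi^2\mathcal G\Psi)\le CB^4,$$
$$\tau(\Psi\mathcal G\Psi)=\log m-\log(j\log2)+O(Bn^{-1/2}).$$

*Proof.* By (2.4), $\|D_a\Phi_k1\|_{(2)}$ is negligible when $|a-k|>B$. The same holds for $\|D_a\Phi_k1\|_{(4)}$, by interpolation with the bounded eighth moment. Thus
$$\|D_a\Psi1\|_{(4)}\le CB .$$
Orthogonality gives the first bound.

Put $w=\mathcal G\Psi1$. Then $\|D_aw\|_{(4)}\le CB/n$. Burkholder's inequality for the martingale $(P_aw)_a$ gives $\|w\|_{(4)}\le CBn^{-1/2}$. With $\Pi_k=P_{k+B}-P_{k-B}$, (2.4) implies
$$\Phi_k\approx\Pi_k\Phi_k+P_{k-B}\Phi_k\Pi_k .$$
Each $D_a$ occurs in at most $2B$ of the $\Pi_k$. By Lemma 2.1(i),
$$\|\Psi w\|_{(2)}\le\Big(2B\sum_k\|\Phi_kw\|_{(2)}^2\Big)^{1/2}+C\sum_k\|\Pi_kw\|_{(4)}+1\le CB^2 .$$
This is the second bound.

For the last assertion, write
$$P_a\Phi1-\sum_{k\le a}\Phi_k1=\sum_{k>a}P_a\Phi_k1-\sum_{k\le a}(I-P_a)\Phi_k1 .$$
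Only the terms with $|k-a|\le B$ matter, so the right side is $O(B)$ in $\|\cdot\|_{(2)}$. Lemma 2.1(ii) gives
$$s_a:=\|P_a\Phi1\|_{(2)}^2=a\log2+O(B\sqrt n),\qquad a\le N+1 .$$
Up to a negligible error, $\tau(\Psi\mathcal G\Psi)=\sum_{a>j+2B}(s_a-s_{a-1})/\nu_a$. The weights $1/\nu_a$ are nonincreasing and at most $C/n$. Summation by parts therefore gives
$$\tau(\Psi\mathcal G\Psi)=\sum_{a=j+2B+1}^{N+1}\frac{\log2}{\nu_a}+O(Bn^{-1/2})=\log\frac Nj+O(Bn^{-1/2}).$$
Finally, $N\log2=m+O(1)$. ∎

**Proposition 3.4.** *There is a random self-adjoint operator $\mathcal R_n$ of finite rank on $\mathcal H_0$, depending on neither $m$ nor $f$, with the following property. Extend it by zero to $\mathcal H$. For each $m\in[n,2n]$, it is very likely that*
$$\|(A_m+M)^{-1}-\mathcal R_n\|\le n^{-1/3}.$$

*Proof.* We work on the events of Lemma 2.2 and Proposition 3.2. Write $\widetilde A=A_m+M$.

**Step 1.** We remove the scales between $j$ and $j+2B$. Let $R^{(j)}$ be the inverse of the compression of $\widetilde A$ to the range of $P+\overline P$, extended by zero. Let $\|u\|=1$ and $h=\widetilde A^{-1}u$. The variational formula for an inverse gives
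$$\langle u,(\widetilde A^{-1}-R^{(j)})u\rangle=\min_{h'\in\operatorname{ran}(P+\overline P)}\langle h-h',\widetilde A(h-h')\rangle\le Cn\|(P_{j+2B}-P_j)h\|^2 .$$
In particular, the left side is nonnegative. The average of the right side over $j$ is at most
$$CB\sum_{a>n/8}\|D_ah\|^2\le\frac{CB}n\langle h,\mathcal Lh\rangle\le\frac{CB}n\langle h,\widetilde Ah\rangle\le\frac{CB}n .$$
Hence
$$\|\widetilde A^{-1}-\operatorname{avg}_jR^{(j)}\|\le CB/n. \tag{3.3}$$

**Step 2.** We compute the effect of the small scales. The compression has blocks
$$A_-=P\widetilde AP,\qquad A_+=\overline P\widetilde A\overline P,\qquad\Xi=\overline P\widetilde AP\approx-\overline P\Psi P .$$
By Proposition 3.2, $\|A_+^{-1}\|\le C/n$ on the range of $\overline P$.

Each of the three operators in Lemma 3.3 is a sum of at most $n^C$ products covered by Lemma 2.2(ii) with $i=j$. The coefficients are bounded. Therefore, in operator norm,
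$$\|\Xi\|\le CB\sqrt n,\qquad\|\Psi\mathcal G\Psi P\|\le CB^2,\qquad P\Psi\mathcal G\Psi P=\Big(\log\frac m{j\log2}\Big)P+O(Bn^{-1/2}).$$
Put $M'=M+\log m$. By (2.1), $A_+\mathcal G\approx\overline P+\overline P(M'-\Psi)\mathcal G$. Thus
$$A_+^{-1}\approx\mathcal G+A_+^{-1}\overline P(\Psi-M')\mathcal G .$$
The last term contributes at most $CB\sqrt n\cdot n^{-1}(B^2+M'Bn^{-1/2})$ to the norm of $\Xi^*A_+^{-1}\Xi$. Consequently,
$$\Xi^*A_+^{-1}\Xi=\Big(\log\frac m{j\log2}\Big)P+O(B^3n^{-1/2}). \tag{3.4}$$

**Step 3.** We identify the large scales. Let $K_k^0$ have kernel $g_k(W_t-W_{t'})$ on $\mathcal H_0$, and put
$$A^{(j)}=\sum_{k<j+B}P\big(\tau(K_k^0)-K_k^0\big)P+\big(M+\log(j\log2)\big)P .$$
This operator depends on neither $m$ nor $f$. For $k<j+B$, the norm $\|K_k-K_k^0\|\le C2^{3k/2}\varepsilon$ is negligible. For $k\ge j+B$, we have $P(\tau_k-K_k)P\approx0$. By (3.4), the terms $\log m$ cancel in the Schur complement:
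$$A_--\Xi^*A_+^{-1}\Xi=A^{(j)}+O(B^3n^{-1/2}).$$

The Schur complement is at least $1$, because $\widetilde A\ge1$. Also $\|A_+^{-1}\Xi\|\le CBn^{-1/2}$. The block inversion formula now gives
$$R^{(j)}=(A^{(j)})^{-1}P+O(B^3n^{-1/2}).$$
Define $\mathcal R_n=\operatorname{avg}_j(A^{(j)})^{-1}P_j$ when all these inverses exist, and $\mathcal R_n=0$ otherwise. The assertion follows from (3.3). ∎

### (III) The limit of $A_n$

**Proposition 3.5.** *There is a random self-adjoint operator $A$ on $\mathcal H_0$, bounded below and with compact resolvent, which does not depend on $f$. In probability,*
$$\|(A_n-\iota)^{-1}-(A-\iota)^{-1}\oplus0\|\to0,\qquad a_n:=\inf\operatorname{spec}A_n\to\inf\operatorname{spec}A .$$

*Proof.* Put $\Theta_n(x)=x/(1-(M+\iota)x)$, so that $(A_m-\iota)^{-1}=\Theta_n((A_m+M)^{-1})$. For bounded self-adjoint $S$ and $S'$,
$$\Theta_n(S)-\Theta_n(S')=(1-(M+\iota)S)^{-1}(S-S')(1-(M+\iota)S')^{-1}.$$
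Each inverse has norm at most $(M^2+1)^{1/2}$. By Proposition 3.4, for $m\in[n,2n]$ it is very likely that
$$\|(A_m-\iota)^{-1}-\Theta_n(\mathcal R_n)\|\le n^{-1/4}. \tag{3.5}$$

Next, $K_k\ge0$ and (2.4) give
$$P_BA_mP_B\le\log m+\sum_{k<2B}\tau_k+1\le M. \tag{3.6}$$
Thus $1\le a_m+M\le2M$. Since $(a_m+M)^{-1}=\|(A_m+M)^{-1}\|$, Proposition 3.4 also shows that $|a_m-a_n|\le n^{-1/4}$ is very likely.

Apply the Borel–Cantelli lemma along the powers of two. Almost surely, along this sequence, $a_n$ has a finite limit and $(A_n-\iota)^{-1}$ has a norm limit $\mathcal R$, with error $O(n^{-1/4})$. Comparison with the preceding power of two gives convergence in probability along the full sequence.

By (3.5), $\mathcal R$ is compact, vanishes on $\mathcal H_0^\perp$, and acts on $\mathcal H_0$ in a way that does not depend on $f$. It inherits the relations $\mathcal R-\mathcal R^*=2\iota\mathcal R^*\mathcal R=2\iota\mathcal R\mathcal R^*$.

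We check that $\mathcal R$ is injective on $\mathcal H_0$. For large powers of two, the variational formula and (3.6) give
$$\frac{\|P_Bh\|^2}{2M}\le\langle h,(A_n+M)^{-1}h\rangle\le(M+2)\,\|h\|\,\|(A_n-\iota)^{-1}h\| .$$
If $\mathcal Rh=0$, then $\|P_Bh\|^2\le CM^2n^{-1/4}\|h\|^2\to0$. For $h\in\mathcal H_0$ we have $P_Bh\to h$, so $h=0$.

The spectral theorem now gives $\mathcal R=(A-\iota)^{-1}\oplus0$ with $A$ self-adjoint. By the Stone–Weierstrass theorem,
$$\chi(A_n)\to\chi(A)\oplus0\quad\text{in norm, for }\chi\in C_0(\mathbb R). \tag{3.7}$$
Taking $\chi$ supported below or near $\lim a_n$ shows that $\lim a_n=\inf\operatorname{spec}A$. ∎

### (IV) Convergence of the resolvents

From now on $m=n$. We use the Birman–Schwinger principle and the associated resolvent formula, as in [3, 13, 16].

Define $T_n:L^2(\mathbb R^4)\to\mathcal H$ by $T_n\varphi=\varphi\circ Z$. It is bounded, and $T_n^*T_n$ is multiplication by $\mu_n$. For $\lambda>0$ put
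$$R_\lambda=(\lambda-\tfrac12\Delta)^{-1},\qquad U_n=T_nR_\lambda,\qquad V_n(\lambda)=K-2\pi^2T_nR_\lambda T_n^* .$$
The operators $V_n(\lambda)$ are nonnegative and increase with $\lambda$.

**Lemma 3.6.** *For each $\lambda>0$, $U_n$ and $V_n(\lambda)$ converge in norm, in probability. Their limits $U:L^2(\mathbb R^4)\to\mathcal H_0$ and $V(\lambda)\oplus0$ do not depend on $f$. Almost surely, $U^*$ is injective on $\mathcal H_0$, and*
$$\inf\operatorname{spec}(A+V(\lambda))\to\infty\qquad\text{as }\lambda\to\infty .$$

*Proof.* The functions $G_0-G_\lambda$ and $G_\lambda*G_\lambda$ are continuous away from the origin. Both are bounded by $C_\lambda(1+\log_+\frac1{|x|})$. Moreover,
$$\sup_x\mathbb E\log_+^4\frac1{|W_t-W_s+x|}\le C(1+|\log|t-s||)^4 .$$
By uniform integrability, the kernel of $V_n(\lambda)$ converges in mean square to $2\pi^2(G_0-G_\lambda)(W_t-W_s)$. Likewise, the kernel of $(U_n-U_{n'})(U_n-U_{n'})^*$ is an alternating sum of four terms, each converging to $G_\lambda*G_\lambda(W_t-W_s)$. This proves both convergences.

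For $h\in\mathcal H_0$ put $\sigma_h=\int_0^1h(t)\delta_{W_t}dt$. Testing against smooth functions gives $U\varphi=(R_\lambda\varphi)(W_\cdot)$ and $U^*h=G_\lambda*\sigma_h$. Almost surely $W$ is injective and $W[0,1]$ has zero Newtonian capacity [11]. The first fact gives $\sigma_h\ne0$ for $h\ne0$, so $U^*$ is injective.

A compact set of zero capacity supports no nonzero element of the Sobolev space $H^{-1}$ [1]. Therefore, for $h\neq0$, Fatou's lemma gives
$$\langle h,V(\lambda)h\rangle\ge c\int|\widehat\sigma_h(\xi)|^2\Big(\frac1{|\xi|^2}-\frac1{2\lambda+|\xi|^2}\Big)d\xi\longrightarrow\infty\qquad(\lambda\to\infty). \tag{3.8}$$
Suppose that the last assertion fails. Then there are $\lambda_k\to\infty$ and unit vectors $h_k$ on which the forms $A+V(\lambda_k)$ stay bounded. Since $A$ has compact resolvent, a subsequence converges to a unit vector $h$. By monotonicity, $\langle h,V(\lambda)h\rangle$ is bounded in $\lambda$. This contradicts (3.8). ∎

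**Proof of Theorem 1.2.** By (1.1) and Lemma 5.3,
$$\Gamma_n(\lambda):=2\pi^2\big(\beta_n^{-1}-T_nR_\lambda T_n^*\big)=A_n+\vartheta_n'+V_n(\lambda),\qquad\vartheta_n'=\vartheta_n+o(1).$$
The operator $\mathbf H_n+\lambda$ is bounded below by a positive constant exactly when $\Gamma_n(\lambda)$ is. In that case the Neumann series gives
$$(\mathbf H_n+\lambda)^{-1}=R_\lambda+2\pi^2U_n^*\Gamma_n(\lambda)^{-1}U_n. \tag{3.9}$$

Every subsequence has a further subsequence along which the limits in Proposition 3.5 and Lemma 3.6 hold almost surely, for all rational $\lambda$. It suffices to work along such a subsequence, with $W$ fixed. The argument then applies to all sequences $\vartheta_n$ at once.

Suppose that $\vartheta_n\to\vartheta$. Choose a rational $\lambda$ with $A+\vartheta+V(\lambda)\ge1$. Choose $\kappa$ with $A_n+\kappa\ge1$ along the subsequence. By (3.7), $S_n=(A_n+\kappa)^{-1/2}$ converges in norm to $(A+\kappa)^{-1/2}\oplus0$. Hence
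$$S_n\Gamma_n(\lambda)S_n=I+S_n\big(\vartheta_n'-\kappa+V_n(\lambda)\big)S_n$$
converges in norm. Its limit is positive, injective, and a compact perturbation of $I$. It is therefore bounded below by a positive constant.

It follows that (3.9) holds for large $n$, and that its right side converges in norm to
$$(\mathbf H^\vartheta+\lambda)^{-1}:=R_\lambda+2\pi^2U^*\big(A+\vartheta+V(\lambda)\big)^{-1}U. \tag{3.10}$$
This bounded self-adjoint operator dominates $R_\lambda$, so it is injective. Thus (3.10) defines a self-adjoint operator $\mathbf H^\vartheta\ge-\lambda$, and (i) follows. By uniqueness of limits, the definition does not depend on $\lambda$.

Since $U^*$ is injective, the last term of (3.10) is nonzero and determines $\vartheta$. If $\varphi\in C_c^\infty(\mathbb R^4\setminus W[0,1])$, then $\mathbf H_n\varphi=-\frac12\Delta\varphi$ for large $n$. Resolvent convergence gives the same identity for $\mathbf H^\vartheta$.

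Finally,
$$a_n+\vartheta'_n\le\inf\operatorname{spec}\Gamma_n(\lambda)\le a_n+\vartheta_n'+\|V_n(\lambda)\| .$$
The first inequality and (3.9) prove (ii). If $\vartheta_n\to-\infty$, the second shows that $\inf\operatorname{spec}\mathbf H_n\le-\lambda$ eventually, for every rational $\lambda>0$. This proves (iii). ∎

**Proof of Theorem 1.4.** Letting $\lambda\downarrow0$ in the positivity criterion gives
$$2\pi^2/\beta_n^*=\|K\|=\tau(K)+\log n-a_n .$$
By Lemma 5.3 and Proposition 3.5, the required limit is $-\inf\operatorname{spec}A$. ∎

## 4. Proof of Theorem 1.3

We keep $W$ fixed and work along a subsequence as above. Constants may now depend on $W$, $\vartheta$ and $\psi$. For large $n$ we have $\mathbf H_n\ge-\lambda$, and $e^{-u\mathbf H_n}\to e^{-u\mathbf H^\vartheta}$ in norm for every $u>0$.

Multiplying $\mathbf Q_n$ by $e^{-sl}$ replaces $\beta_n$ by $\beta_n-2\pi^2s/n^2$. By (1.1), this replaces $\vartheta_n$ by $\vartheta_n+s+o(1)$.

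**Step 1.** We prove tightness by Davies' method of exponential weights [10]. For $\xi\in\mathbb R^4$, the semigroup
$$\varphi\longmapsto\mathbf E_x\Big[\exp\Big(\beta_n\int_0^u\mu_n(X_r)\,dr+\xi\cdot(X_u-x)\Big)\varphi(X_u)\Big]$$
has generator $-\mathbf H_n+\xi\cdot\nabla+\frac12|\xi|^2$. Since $\xi\cdot\nabla$ is antisymmetric, its norm on $L^2$ is at most $e^{u(\lambda+|\xi|^2/2)}$.

Let $\zeta$ range over the eight vectors $\pm e_i$, and put $w(x)=(\sum_\zeta e^{\zeta\cdot x})^{-1}$. Then $w\in L^2$ and
$$1=\sum_\zeta e^{\zeta\cdot X_0}\,e^{\zeta\cdot(X_1-X_0)}\,w(X_1).$$
Insert this identity and apply the semigroup bound on $[0,u]$, $[u,v]$ and $[v,1]$. We obtain
$$\int e^{\xi\cdot(X_v-X_u)}\,d\mathbf Q_n\le Ce^{(v-u)|\xi|^2},\qquad0\le u<v\le1 .$$
The choice $\xi=0$ bounds the total masses. The choices $\xi=\pm e_i/\sqrt{v-u}$ give $\int|X_v-X_u|^4d\mathbf Q_n\le C(v-u)^2$. Since $X_0$ lies in the support of $\psi$, Kolmogorov's criterion gives tightness of the paths. The mass bound at $\vartheta-1$ bounds $\int e^l\,d\mathbf Q_n$, so the pairs are tight as well.

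**Step 2.** We identify the limit. Let $0=u_0<\dots<u_k=1$, let $\varphi_0,\dots,\varphi_k\in C_c(\mathbb R^4)$, and let $s\ge0$. By the Feynman–Kac formula, every limit point $\mathbf Q^\vartheta$ satisfies
$$\int e^{-sl}\prod_{i=0}^k\varphi_i(X_{u_i})\,d\mathbf Q^\vartheta=\big\langle\psi\varphi_0,\ e^{-u_1\mathbf H^{\vartheta+s}}\varphi_1\cdots e^{-(u_k-u_{k-1})\mathbf H^{\vartheta+s}}\varphi_k\big\rangle. \tag{4.1}$$
These integrals determine the measure and do not depend on $f$. They also give $d\mathbf Q^{\vartheta+s}=e^{-sl}d\mathbf Q^\vartheta$ for $s\ge0$, and hence for all $s$.

**Step 3.** We describe the support. Let $\mathbf P_n$ be the law of $(X,L_n)$ under $\mathbf P$. Since $W[0,1]$ is polar, $\mathbf P_n\to\mathbf P\otimes\delta_0$. The measure $\mathbf Q_n-\mathbf P_n$ is nonnegative and is carried by paths that come within $C\varepsilon$ of $W[0,1]$. Its limit $\mathbf Q_*^\vartheta$ is therefore carried by paths that meet $W[0,1]$.

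By (3.10), $\mathbf H^{\vartheta+s}\to-\frac12\Delta$ in the norm resolvent sense as $s\to\infty$, with a uniform lower bound. Thus (4.1) gives
$$\int1_{\{l=0\}}\varphi(X_1)\,d\mathbf Q^\vartheta=\langle\psi,e^{\Delta/2}\varphi\rangle=\mathbf E\varphi(X_1),\qquad\varphi\in C_c(\mathbb R^4).$$
It follows that $\mathbf Q_*^\vartheta(l=0)=0$.

**Step 4.** We show that $\mathbf Q_*^\vartheta\neq0$. The operator $e^{-\mathbf H^\vartheta/3}-e^{\Delta/6}$ preserves positivity, being a limit of operators that do. It is nonzero by Theorem 1.2. Take a nonzero $\varphi\ge0$ in $C_c(\mathbb R^4)$. Keeping the weight only during $[\frac13,\frac23]$ and passing to the limit gives
$$\int\varphi(X_1)\,d\mathbf Q_*^\vartheta\ge\big\langle e^{\Delta/6}\psi,\ (e^{-\mathbf H^\vartheta/3}-e^{\Delta/6})\,e^{\Delta/6}\varphi\big\rangle .$$
The right side is positive, because $e^{\Delta/6}\psi$ and $e^{\Delta/6}\varphi$ are strictly positive. ∎

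## 5. Appendix

In the first two lemmas, $W$ runs for all positive times and has an arbitrary starting point. We use Kac's moment formula
$$\mathbb E_x\Big(\int_0^\infty V(W_t)\,dt\Big)^p=p!\,(G_0V)^p1(x),\qquad V\ge0, \tag{5.1}$$
in which $G_0$ acts by convolution and $V$ by multiplication. The first lemma is Khasminskii's estimate.

**Lemma 5.1.** *If $V\ge0$ and $G_0*V\le v$, then $\mathbb P(\int_0^\infty V(W_t)dt>xv)\le2e^{-x/2}$. If $V$ is the indicator of a set $E$, or an average of translates of this indicator, one may take $v=C|E|^{1/2}$.*

*Proof.* By (5.1) the $p$-th moment is at most $p!\,v^p$. Sum the exponential series and apply Markov's inequality. The second assertion holds because a centered ball maximizes $\int_EG_0$ among sets of given volume. ∎

We also use the sharp Sobolev inequality of Aubin and Talenti [18], which in $\mathbb R^4$ reads
$$\|\nabla\varphi\|_2^2\ge S_4\|\varphi\|_4^2,\qquad S_4^2=32\pi^2/3. \tag{5.2}$$

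**Lemma 5.2.** *Let $\nu$ be a probability measure on $\mathbb R^4$, and put $\mu=\nu*\int_0^\infty\delta_{W_t}dt$. Let $Q_0$ be the unit cube, and let*
$$\mathcal F_J=\{\varphi\in C_c^\infty(\mathbb R^4):\ \|\nabla\varphi\|_2^2\le4\pi^2,\ \|\nabla\varphi\|_\infty\le2^{J/2}\}.$$
*There is an absolute constant $J_0$ such that, for integers $J\ge J_0$ and for $x\ge J^{10}$,*
$$\mathbb P\Big(\sup_{\varphi\in\mathcal F_J}\int_{Q_0}\varphi^2d\mu>x\Big)\le e^{-1.28x}.$$

*Proof.* **Step 1.** We treat a single $\varphi\in\mathcal F_J$. By (5.2) and the gradient bound, $|\varphi|\le C2^{J/2}$ on $Q_0$. Write $\int_{Q_0}\varphi^2d\mu=\int_0^\infty V(W_t)dt$, where $V$ is an average of translates of $1_{Q_0}\varphi^2$. Then
$$\|V\|_1+\|V\|_\infty\le C2^J,\qquad\|V\|_2\le\|\varphi\|_4^2\le4\pi^2/S_4 .$$
A second application of (5.2) gives
$$\|V^{1/2}G_0V^{1/2}\|=\sup_u\frac{\int Vu^2}{\frac12\|\nabla u\|_2^2}\le\frac{2\|V\|_2}{S_4}\le\frac{8\pi^2}{S_4^2}=\frac34 .$$

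For $p\ge2$ and a starting point $z$,
$$(G_0V)^p1(z)=\big\langle V^{1/2}\,G_0*(VG_0(z-\cdot)),\ (V^{1/2}G_0V^{1/2})^{p-2}V^{1/2}\big\rangle .$$
Since $G_0\in L^{4/3}+L^\infty$, Young's inequality bounds the $L^2$ norm of the first vector by $e^{CJ}$. Thus the $p$-th moment in (5.1) is at most $e^{CJ}p!\,(3/4)^p$. This bound also holds for $p=1$. As $1.3<4/3$,
$$\mathbb P\Big(\int_{Q_0}\varphi^2d\mu>x'\Big)\le e^{CJ-1.3x'},\qquad x'>0. \tag{5.3}$$

**Step 2.** We show that few cubes carry much mass. For $0\le i<J$, call a dyadic cube $Q\subset Q_0$ of side $2^{-i}$ *heavy* if $\mu(Q)>xJ^{-3}4^{-i}$. Apply Lemma 5.1 to the union of $J^7$ given cubes of this size. They are all heavy with probability at most $2e^{-cx\sqrt J}$. There are at most $e^{CJ^8}$ such choices.

Therefore, outside an event of probability $e^{-2x}$, there are fewer than $J^8$ heavy cubes in total, and $\mu(Q_0)\le Jx$.

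**Step 3.** We construct a small deterministic net. Consider a family $\mathcal S$ of at most $J^8$ dyadic cubes, of levels below $J$, that includes $Q_0$. Choose $\mathcal F(\mathcal S)\subset\mathcal F_J$ with the following property. For every $\varphi\in\mathcal F_J$ there is $\varphi^*\in\mathcal F(\mathcal S)$ whose averages over the children of cubes in $\mathcal S$ differ from those of $\varphi$ by at most $2^{-J}$.

There are at most $16J^8$ such averages, each bounded by $C2^{J/2}$. Thus $e^{CJ^9}$ functions suffice. There are at most $e^{CJ^9}$ families $\mathcal S$, so the union $\mathcal F^*$ of these sets has at most $e^{CJ^9}$ elements.

Suppose that the conclusions of Step 2 hold. Let $\mathcal S$ consist of $Q_0$ and the heavy cubes, and put $\chi=\varphi-\varphi^*$. Let $\chi_i$ be obtained by averaging $\chi$ over the cubes of level $i$. Then $|\chi_0|\le2^{-J}$ and $|\chi-\chi_J|\le C2^{-J/2}$ on $Q_0$. On a cube of level $i$ in $\mathcal S$, we have $|\chi_{i+1}-\chi_i|\le2^{1-J}$. On any other cube $Q$ of level $i$, Poincaré's inequality gives
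$$\int_Q|\chi_{i+1}-\chi_i|^2d\mu\le C4^i\mu(Q)\int_Q|\nabla\chi|^2\le CxJ^{-3}\int_Q|\nabla\chi|^2 .$$
Sum over the cubes of each level, and then use the triangle inequality over the $J$ levels. This yields
$$\|\varphi-\varphi^*\|_{L^2(Q_0,\mu)}\le C\sqrt{x/J}.$$

If the supremum in the lemma exceeds $x$, some $\varphi^*\in\mathcal F^*$ therefore satisfies $\int_{Q_0}(\varphi^*)^2d\mu>(1-CJ^{-1/2})x$. By (5.3), the probability in the lemma is at most
$$e^{-2x}+\exp\big(CJ^9-1.3(1-CJ^{-1/2})x\big).$$
For large $J$ and $x\ge J^{10}$, this is at most $e^{-1.28x}$. ∎

**Lemma 5.3.** *For $\varepsilon=e^{-n/2}$, we have $\tau(K)=n+c_f+o(1)$.*

*Proof.* For Brownian motion from the origin, integrating the heat kernel over $[t,\infty)$ gives $\mathbb E|W_t+z|^{-2}=|z|^{-2}(1-e^{-|z|^2/2t})$. Put $a=\varepsilon^2|y-y'|^2/2$. Then $\tau(K)$ is the average, under $f(y)f(y')\,dy\,dy'$, of
$$\int_0^1(1-t)\frac{1-e^{-a/t}}a\,dt=\int_a^\infty\frac{1-e^{-v}}{v^2}\,dv-1+o(1)=\log\frac1a-\gamma+o(1).$$
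The error is uniform because $a\le C\varepsilon^2$. The result follows from the definition of $c_f$. ∎

## References

[1] D. R. Adams and L. I. Hedberg, *Function Spaces and Potential Theory*, Springer, 1996.

[2] S. Albeverio, J. E. Fenstad, R. Høegh-Krohn, W. Karwowski and T. Lindstrøm, Perturbations of the Laplacian supported by null sets, with applications to polymer measures and quantum fields, *Phys. Lett. A* 104 (1984).

[3] S. Albeverio, F. Gesztesy, R. Høegh-Krohn and H. Holden, *Solvable Models in Quantum Mechanics*, Springer, 1988.

[4] A. Asselah, B. Schapira and P. Sousi, Capacity of the range of random walk on $\mathbb Z^4$, *Ann. Probab.* 47 (2019).

[5] J. Bi and F. Xu, A first-order limit law for functionals of two independent fractional Brownian motions in the critical case, *J. Theoret. Probab.* 29 (2016).

[6] P. Biane, Comportement asymptotique de certaines fonctionnelles additives de plusieurs mouvements browniens, *Séminaire de Probabilités XXIII*, Springer, 1989.

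[7] F. Caravenna, R. Sun and N. Zygouras, The critical 2d stochastic heat flow, *Invent. Math.* 233 (2023).

[8] F. Castell, Large deviations for intersection local times in critical dimension, *Ann. Probab.* 38 (2010).

[9] S. E. Cheremshantsev, Hamiltonians with zero-range interactions supported by a Brownian path, *Ann. Inst. H. Poincaré Phys. Théor.* 56 (1992).

[10] E. B. Davies, *Heat Kernels and Spectral Theory*, Cambridge University Press, 1989.

[11] A. Dvoretzky, P. Erdős and S. Kakutani, Double points of paths of Brownian motion in $n$-space, *Acta Sci. Math. (Szeged)* 12 (1950).

[12] P. Exner and S. Kondej, Curvature-induced bound states for a $\delta$ interaction supported by a curve in $\mathbb R^3$, *Ann. Henri Poincaré* 3 (2002).

[13] Y. Gu, J. Quastel and L.-C. Tsai, Moments of the 2D SHE at criticality, *Probab. Math. Phys.* 2 (2021).

[14] G. F. Lawler, *Intersections of Random Walks*, Birkhäuser, 1991.

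[15] J.-F. Le Gall, Propriétés d'intersection des marches aléatoires. II. Étude des cas critiques, *Comm. Math. Phys.* 104 (1986).

[16] A. Posilicano, A Krein-like formula for singular perturbations of self-adjoint operators and applications, *J. Funct. Anal.* 183 (2001).

[17] J. Song, F. Xu and Q. Yu, Limit theorems for functionals of two independent Gaussian processes, arXiv:1711.10642.

[18] G. Talenti, Best constant in Sobolev inequality, *Ann. Mat. Pura Appl.* 110 (1976).
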